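\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\ppp}{\mathcal P}
\newcommand{\qq}{\mathcal Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\dd}{\partial}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Hom}{\operatorname{Hom}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{exa}[lem]{Example}

\begin{document}

\title{Enumerative tropical geometry in $\R^2$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Mikhalkin's correspondence theorem to algebraically closed fields of any odd characteristic $p$, for every Newton polygon and every genus. The multiplicity of a tropical curve has to be computed in a sublattice of $p$-power index determined by the curve. In particular, for smooth toric surfaces the numbers of curves are the same as over $\C$. The formula fails in characteristic $2$.
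\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta\subset\R^2$ be a convex lattice polygon with $s$ lattice points on its boundary, and let $g\ge0$. Finitely many irreducible curves of genus $g$ with Newton polygon $\Delta$ pass through $s+g-1$ general points of $(\C^*)^2$. Mikhalkin's correspondence theorem \cite[Theorem 1]{Mi} expresses their number as a sum of multiplicities $\mult(C)$ over the tropical curves $C$ through $s+g-1$ general points of $\R^2$.

The same problem can be posed over an algebraically closed field of characteristic $p$. The answer is still finite \cite{Ty13}, but it can change. For the triangle with vertices $(-1,-1)$, $(1,0)$, $(0,1)$ there are three rational curves through two points over $\C$, and only one for $p=3$. On the other hand, there are still $12$ rational plane cubics through eight points for $p=3$, although tropical cubics can have multiplicity $3$. So one cannot simply remove the factors $p$ from $\mult(C)$.

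The main result of this paper gives the correct multiplicity. Let $\iota(C)$ be the largest power of $p$ dividing the index of the lattice spanned by the weighted edge vectors of $C$. For every odd $p$, every $\Delta$ and every $g$, the tropical curve $C$ accounts for exactly
$$\mult(C)/\iota(C)^{2g+s-2}$$
distinct algebraic curves. For $p=2$ this number is only an upper bound. We show by an example that it need not be attained, and we do not determine the exact count in that case.

Tyomkin \cite{Ty12} proved the correspondence theorem in large characteristic, where $p$ does not divide the multiplicities. In small characteristic the difficulty is that a general curve of a Severi variety may have cusps, and then distinct solutions merge. In \cite{Ty13} Tyomkin constructed such Severi varieties by means of inseparable isogenies of tori. Christ, He and Tyomkin proved that general curves are nodal for $\mathbb P^2$ in all characteristics \cite{CHT23}, for $h$-transverse polygons of width less than $p$ \cite{CHT22}, and for the ``very admissible'' $h$-transverse polygons in all characteristics \cite{CHT25}. These results use floor decompositions, which most polygons do not admit. We prove that for odd $p$ and arbitrary $\Delta$, inseparable isogenies are the only source of cusps on general curves.

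Our method is to degenerate curves within one component of a Severi variety by crossing walls between tropical types. This technique is due to Christ, He and Tyomkin. Lemmas \ref{balance} and \ref{cross} are versions of their results. Flattened cycles and modular curves at $2$-valent vertices appear in \cite{CHT22}, and self-intersections of floor decomposed curves are removed in \cite{CHT25}. Sublattices were used as invariants of components by Lang and Tyomkin \cite{LT}. Here we show that every component, for every polygon, contains a tropical curve dual to a triangulation. We then move the vertices of this triangulation until no place is left for a cusp.

Sections 2 and 3 set up the tropical and the algebraic problems. Section 4 studies degenerations and is valid for all $p$. Section 5 states the main theorems and Section 6 proves them.

\section{Tropical curves and their multiplicities}

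\subsection{Combinatorial types}
We assume that $\Delta$ has non-empty interior and put
$$n=s+g-1,\qquad d=s+g-3.$$
Let $v_1,\dots,v_s$ be the primitive outward normals to the $s$ primitive segments of $\dd\Delta$.

A {\em type} $\Theta$ is a connected graph with $s$ ends and a slope $u_e\in\Z^2$ on each oriented edge. The slopes are balanced at the vertices, and the ends have slopes $v_i$. Tropical curves of type $\Theta$ up to translation form the cone $M_\Theta$ of positive lengths $(\ell_e)$ of bounded edges such that $\sum\ell_eu_e=0$ along every cycle. A vertex is {\em flat} if all its slopes are parallel.

\begin{prop}[Gathmann and Markwig {\cite[Proposition 3.9]{GM}}]\label{GM}
Suppose that $\Theta$ has first Betti number $g'$, no zero slopes and no flat vertices, and that $M_\Theta\ne\emptyset$. If $\Theta$ is $3$-valent then $\dim M_\Theta=s+g'-3$. If it is $3$-valent except for one $4$-valent vertex, or except for two $4$-valent vertices joined by two edges, then $\dim M_\Theta=s+g'-4$. In all other cases the dimension is smaller.
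\end{prop}

We call $\Theta$ {\em ordinary} if it is as in this proposition, is $3$-valent and has $g'=g$. Shrinking edges of an ordinary type creates no flat vertices. Indeed, a linear function that kills all slopes leaving a bounded connected subgraph is constant on it, by the maximum principle. Hence on a facet of $M_\Theta$ one of the following happens.
\begin{itemize}
\item[(W1)] One edge shrinks and produces a $4$-valent vertex.
\item[(W2)] A cycle of three edges shrinks to a $3$-valent vertex.
\item[(W3)] Two edges shrink and produce two $4$-valent vertices joined by two parallel edges.
\end{itemize}

\subsection{The tropical enumerative problem}
Let $\ppp\subset\R^2$ consist of $n$ points in tropical general position \cite[Definition 4.7]{Mi}. There are finitely many irreducible tropical curves $C$ of degree $\Delta$ and genus at most $g$ through $\ppp$. They are simple and of ordinary type, their vertices avoid $\ppp$, and cutting them at $\ppp$ leaves trees with one end each \cite[Proposition 4.13, Lemma 4.20]{Mi}.

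The multiplicity of a vertex is $|\det(u_e,u_{e'})|$ for any two of its edges, and $\mult(C)$ is the product over the $2g+s-2$ vertices.

\begin{defn}
Let $N_C\subset\Z^2$ be the smallest sublattice of $p$-power index containing all slopes of $C$, and let $\iota(C)$ be its index. We set
$$\mult_p(C)=\mult(C)/\iota(C)^{2g+s-2}.$$
This is the multiplicity of $C$ computed in $N_C$. For a reducible curve we take the product over its components, a straight line contributing $1$.
\end{defn}

\subsection{Triangulations}
A {\em configuration} $A$ consists of all lattice points of $\dd\Delta$ and $g$ interior lattice points. A {\em triangulation of $A$} means a regular triangulation of $\Delta$ with vertex set $A$. It is dual to an ordinary type.

The strictly concave functions on $A$ form a convex cone, and a generic one induces a triangulation of $A$. In codimension one inside this cone, two triangles merge into a convex quadrilateral. A regular triangulation with vertex set $A\smallsetminus\{u\}$, where $u$ is an interior point, corresponds to a codimension one piece of the boundary of the cone. It is of kind (W2) if $u$ is inside a triangle and of kind (W3) if $u$ is on an edge. We call all these {\em subdivisions of codimension one}.

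To {\em insert} a point into a regular subdivision of a polygon, we give it a very low height if it lies outside the polygon, and a height slightly above the given function otherwise. The result is regular, and cells not containing the point are unchanged.

We write $a\equiv b$ if $a-b\in p\Z^2$. A lattice segment or triangle is {\em null} if all its vertices are congruent. A triangle is {\em degenerate} if a non-constant affine function $\Z^2\to\F_p$ vanishes at its vertices.

\section{Algebraic curves in $(K^*)^2$}

\subsection{The enumerative problem}
Let $K$ be a complete algebraically closed non-Archimedean field of characteristic $p>0$ with value group $\R$. Let $k\subset K$ be the algebraic closure of $\F_p$, and put $\Log=(\log|\cdot|,\log|\cdot|)$.

\begin{defn}
The number $N_p^{\irr}(g,\Delta)$ counts the distinct irreducible curves in $(K^*)^2$ of geometric genus $g$ with Newton polygon $\Delta$ through $n$ general points. The number $N_p(g,\Delta)$ counts all reduced curves in the same way, with $1-g$ additive over components.
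\end{defn}

These numbers are separable degrees of maps defined over $k$, so they are the same for all algebraically closed fields of characteristic $p$.

A {\em parameterized curve} is a smooth projective curve $Y$ of genus $g$ with distinct points $\xi_1,\dots,\xi_s$ and a map $f:Y\smallsetminus D\to(K^*)^2$, where $D=\sum\xi_i$. We require that each monomial $m$ has a pole of order $\langle m,v_i\rangle$ at $\xi_i$. The dual graph of the stable reduction of $(Y,D)$ carries a tropical curve, the tropicalization of $f$; see \cite{Ty12}. A node with equation $tt'=q_e$ has length $-\log|q_e|$.

Let $\qq=\{Q_1,\dots,Q_n\}$ satisfy $\Log\qq=\ppp$. Consider the normalization of a curve counted by $N^{\irr}_p(g,\Delta)$ through $\qq$. Its tropicalization has genus at most $g$ and at most $s$ ends. By general position it is simple and of ordinary type, so the normalization is a parameterized curve. Conversely, a parameterized curve through $\qq$ is birational onto its image, since its tropical image has edges of weight $1$.

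\subsection{Logarithmic forms}
It is convenient to index monomials by affine functions $\varphi:\Z^2\to\Z$ on the plane of $\Delta$, modulo constants. We write $f^\varphi$ for the monomial whose order at $\xi_i$ is the counterclockwise increment of $\varphi$ along the $i$th segment of $\dd\Delta$. The form
$$\omega_\varphi=df^\varphi/f^\varphi\in H^0(Y,K_Y+D)$$
depends only on $\varphi$ modulo $p$. It vanishes identically if and only if $f^\varphi$ is a $p$th power.

As the $v_i$ are primitive, these sections have no common zero on $D$. Thus $f$ is an immersion if and only if they have no common zero at all. In that case the logarithmic normal bundle of $f$ is $K_Y+D$.

\subsection{Lifts of a tropical curve}
We recall the theta functions of \cite{MD,GP}. Pointed curves whose stable reduction has a given $3$-valent dual graph of genus $g$ are Mumford curves. They are parameterized by the numbers $0<|q_e|<1$, where the coordinates at each node are normalized by the three special points of each component.

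Let $a=(a_e)$ be balanced integer slopes on the graph. There is a meromorphic function $F_a$ on the Schottky cover, unique up to a scalar, such that $\log|F_a|$ has slopes $a$ and all zeros and poles lie over the ends. It is automorphic. Its multiplier along a cycle has the form
\begin{equation}\label{theta}
\pm(1+\varepsilon(q))\prod q_e^{-a_e},\qquad|\varepsilon|<1,
\end{equation}
where $\varepsilon$ is analytic and the product runs along the cycle. The same holds for the ratio of its values along a path between two ends of slope $0$. To see this, decompose $a$ into paths and cycles. Then $F_a$ is a convergent product of M\"obius functions, and \eqref{theta} is the corresponding product of cross-ratios.

\begin{lem}\label{frob}
Suppose that the tropicalization of $f$ has ordinary type, with all slopes in a sublattice $N'$ of $p$-power index. Then $f$ factors uniquely through the isogeny $N'\otimes K^*\to(K^*)^2$.
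\end{lem}

\begin{proof}
A character of $N'\otimes K^*$ gives integer slopes $a$. Some $p^j$th power of $F_a$ is a scalar multiple of a monomial in $f$. So the multipliers of $F_a$ are $p^j$th roots of unity. They equal $1$, and $F_a$ descends to $Y$.
\end{proof}

Let $C$ be an irreducible tropical curve through $\ppp$. A {\em lift} of $C$ is a parameterized curve with tropicalization $C$, together with points $\pi_j\in Y$ such that $f(\pi_j)=Q_j$.

\begin{prop}\label{length}
The lifts of $C$ are the points of a finite scheme of length $\mult(C)$. A lift is a reduced point if $f$ is an immersion and $H^0(K_Y+D-\sum\pi_j)=0$.
\end{prop}

\begin{proof}
Attach an end of slope $0$ to $C$ at each point of $\ppp$. The unknowns are the $3g-3+s+n$ parameters $q_e$ and the two scalars in the coordinates of $f$, in total $2g+2n$. The equations say that the $2g$ multipliers equal $1$ and that $f(\pi_j)=Q_j$. By \eqref{theta} they are monomial up to factors $1+\varepsilon$.

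We compute the determinant of the exponents. Introduce the positions of all vertices as unknowns, with one vector equation for each bounded edge. The marked vertices have prescribed positions. Orient each tree of $C\smallsetminus\ppp$ towards its end. The position of an unmarked vertex and the lengths of its two incoming edges $e,e'$ are found from the preceding vertices by a system with determinant $\pm\det(u_e,u_{e'})$. So the whole system is block triangular with determinant $\pm\mult(C)$.

In particular the absolute values of the unknowns are determined. After rescaling, our equations describe a fiber of a map between affinoid tori. Its reduction is an isogeny of degree $\mult(C)$, which is finite and free in any characteristic. A monomial basis lifts by successive approximation, so the map is finite and free of the same degree.

A tangent vector to the fiber gives a first order deformation of the lift. For an immersion these deformations form the space $H^0(K_Y+D-\sum\pi_j)$.
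\end{proof}

\section{Degenerations within a Severi component}

\subsection{The cone complex}
A parameterized curve is determined by $(Y,\xi_1,\dots,\xi_s)$ up to translation. These pointed curves form a closed subset of $M_{g,s}$ defined over $k$. A {\em Severi component} is an irreducible component $V$ of this subset whose curves pass through $n$ general points.

Choose $\ppp$ with $\Q$-linearly independent coordinates and a general $\qq$ over it. By Proposition \ref{length} the evaluation map has a finite fiber over $\qq$, so $\dim V=d$. The edge lengths of the resulting tropical curves span a $\Q$-vector space of dimension at least $2n-n-2=d$.

By \cite{dJ} there is a smooth projective variety $B$, generically finite over $V$, carrying a split stable model of the family which is smooth outside a simple normal crossing divisor. Each stratum of this divisor has a simplicial cone. The type is constant along the stratum, and the orders of the $q_e$ define a linear map $\ell$ on the cone.

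A {\em chamber} is a $d$-dimensional cone on which $\ell$ is injective. A {\em wall} is a facet $\rho$ of a chamber. The closure of its stratum is a complete curve $B_\rho$, and the $d$-dimensional cones $\sigma\supset\rho$ correspond to points of $B_\rho$. A {\em path} is a sequence of chambers in which consecutive ones share a wall. By the choice of $\ppp$ above, some chamber has ordinary type.

\begin{lem}\label{balance}
Suppose that all components of the stable curve have constant moduli along $B_\rho$. Let $r_\sigma$ be the generator of $\sigma$ not in $\rho$. Then $\sum_{\sigma\supset\rho}\ell(r_\sigma)$ lies in the span of $\ell(\rho)$.

Consequently, suppose that a chamber has a $3$-valent type $\Theta$ of genus $g$ with $\dim M_\Theta=d$. Then a generic segment from its image to a point of $M_\Theta$, or of a facet of $M_\Theta$, lifts to a path.
\end{lem}

\begin{proof}
Near $B_\rho$ the equation $q_e=0$ defines a combination of boundary divisors with coefficients $\ell_e$. Its line bundle restricts on $B_\rho$ to the tensor product of the tangent lines to the two branches of the node. This has degree $0$, since the family is isotrivial, and the first claim follows.

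It applies to all walls mapped into $M_\Theta$. So whenever the segment leaves a chamber through such a wall, there is a chamber on the other side.
\end{proof}

Consider a wall of kind (W3) dual to triangles $(a,b,x)$ and $(a,b,y)$ with a point $u\in(a,b)$. On the first component choose the coordinate $t$ equal to $0$ and $\infty$ at the nodes or ends dual to $[a,x]$ and $[b,x]$, and to $1$ at the first of the two parallel edges. Let $\lambda$ be its value at the second. Define $t'$ and $\lambda'$ on the other component in the same way.

Let $\psi$ be a primitive affine function vanishing on $[a,b]$, with $\psi(x)=h>0$ and $\psi(y)=-h'<0$. On the two components $f^\psi$ reduces to multiples of $t^{-h}$ and $t'^{-h'}$. Comparing values at the two nodes gives
\begin{equation}\label{ratio}
\lambda^h=\lambda'^{h'}.
\end{equation}

\begin{lem}\label{cross}
Let $\rho$ be a wall whose graph has genus $g$.
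\begin{enumerate}
\item Suppose that $\rho$ is $3$-valent except for one $4$-valent vertex, which is resolved in some adjacent chamber. Then all three resolutions occur in adjacent chambers.
\item Suppose that $\rho$ is as in \eqref{ratio} and that one of its $4$-valent vertices is resolved in some adjacent chamber. Then the triangulations obtained by inserting $u$ and by inserting $a+b-u$ both occur in adjacent chambers.
\end{enumerate}
\end{lem}

\begin{proof}
The cross-ratio is non-constant on $B_\rho$, so it takes the values $0,1,\infty$. At each such point a new edge appears, so the corresponding cone is a chamber. In the second case $\lambda$ and $\lambda'$ have the same zeros and poles by \eqref{ratio}. These give the two orders of the parallel edges.
\end{proof}

\subsection{Removing self-intersections}

\begin{prop}\label{triang}
Some chamber is dual to a triangulation of a configuration.
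\end{prop}

\begin{proof}
Consider the ordinary types $\Theta$ of chambers for which the sum of the vertex multiplicities is maximal. Glue the triangles dual to the vertices of $\Theta$ by translations, along the sides dual to bounded edges. We get a connected flat surface $X$ with $s$ boundary edges. The angle at an interior vertex of $X$ is a multiple of $2\pi$. Call a vertex {\em excessive} if its angle exceeds $2\pi$ in the interior, or $\pi$ on the boundary.

A function $\eta$ on the vertices of $X$ extends linearly to the triangles. Its gradients define a vector $(\ell_e(\eta))$ in the span of $M_\Theta$. We have $\ell_e(\eta)\ge0$ if and only if $\eta$ is concave across the side dual to $e$.

\smallskip
{\em Step 1: the facets of $M_\Theta$.} Every facet can be reached by Lemma \ref{balance}. At a facet (W1) two triangles form a quadrilateral. If it is strictly convex, Lemma \ref{cross} allows us to flip its diagonal, and this does not change $X$. If it has a reflex angle, the resolution pairing the two sides at that angle has a larger sum of multiplicities. This is impossible.

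Suppose that it has a straight angle. Then two edges $e_1,e_2$ leave the $4$-valent vertex in the same direction, with slopes $u_1,u_2$. We claim that both are ends. If not, take the resolution that merges them. Its curves are given by a curve of the facet and the length of the merged edge, so its cone has dimension $d$. Lengthen the merged edge until one of the two edges, say $e_1$, disappears.

The edges $e_1,e_2$ have no common second endpoint, as it would be flat. For a generic curve they do not disappear simultaneously, since a type with a $5$-valent vertex has dimension less than $d-1$. So we reach a $4$-valent vertex with slopes $-u_1-u_2,u_2,u_3,u_4$, where $u_3+u_4=u_1$. Resolve it by pairing $u_3$ with $-u_1-u_2$. This gives an ordinary type, in which the multiplicity $|\det(u_1,u_3)|$ is replaced by
$$|\det(u_1+u_2,u_3)|+|\det(u_2,u_4)|$$
and the sum of the others is unchanged. This contradicts maximality. Hence the straight angle is the whole angle at a boundary vertex of $X$.

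At facets (W2) and (W3) a triangle or a trapezoid of the tropical curve collapses. It is dual to an interior vertex of $X$ with angle $2\pi$.

Thus every facet either is a flip, or is given by an inequality
\begin{equation}\label{facet}
\eta(P')\ge\sum\alpha_i\eta(P_i).
\end{equation}
Here $P'$ is not excessive, and $P'=\sum\alpha_iP_i$ is a convex combination of two or three of its neighbors.

\smallskip
{\em Step 2: there is no excessive vertex.} Suppose that $P$ is one. Let $\eta$ equal $0$ at $P$ and $1$ at the other vertices. Among all such pairs $(\Theta,P)$ choose one with maximal $\int_X\eta$. The inequalities \eqref{facet} hold for $\eta$. The inequalities of the flips hold too, since otherwise a flip would increase the integral. Hence $\eta$ is concave across all sides.

Near $P$ the function $\eta$ is non-negative and homogeneous. By concavity on a half-disk it vanishes on any two rays from $P$ that make an angle $\pi$. Since the angle at $P$ exceeds $\pi$, it vanishes on an open sector. A non-negative locally concave function vanishing on an open set vanishes everywhere. This is absurd, as $X$ has at least three vertices.

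\smallskip
{\em Step 3.} By the Gauss--Bonnet formula, $X$ is a disk or a flat annulus with geodesic boundary. The annulus is excluded because the $v_i$ are not all parallel. So $X$ is a flat disk with locally convex boundary, that is, a convex polygon. It has the same boundary edges as $\Delta$, so it is $\Delta$.
\end{proof}

We say that a configuration $A$ {\em occurs} if some chamber is dual to a triangulation of $A$. A path {\em preserves} a triangle if the corresponding three-pointed rational component persists in all its chambers and walls.

\begin{lem}\label{path}
Let a chamber be dual to a triangulation $\TT$ of $A$, and let $\mathcal S$ be a subdivision of codimension one. Then a path leads from this chamber to a wall dual to $\mathcal S$. It preserves the triangles common to $\TT$ and $\mathcal S$. Any triangle of $\TT$ contained in a cell of $\mathcal S$ is preserved up to the last wall.
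\end{lem}

\begin{proof}
Join generic concave functions inducing $\TT$ and $\mathcal S$ by a segment, and apply Lemmas \ref{balance} and \ref{cross}(1).
\end{proof}

\subsection{Elliptic vertices}
An {\em elliptic wall} has one component $E$ of genus $1$ with non-constant $j$-invariant, and all its other components are three-pointed rational curves. We assume that $E$ has three special points and is dual to a triangle $T$, or has two and is dual to a segment $T$. Walls of kind (W2) are elliptic.

A {\em cusp} is a point of $B_\rho$ where $E$ degenerates to a cycle. We say that a cusp {\em represents} a lattice point $u\in T$, other than a vertex, if this cycle is dual to $u$. For $u$ inside a triangle this means the subdivision of $T$ into three triangles at $u$. For $u$ on a side $[a,b]$ it means two parallel edges dual to $[a,u]$ and $[u,b]$.

\begin{lem}\label{igusa}
For an elliptic wall there is an affine lattice $\Lambda\subset\Z^2$ in the affine span of $T$, containing its vertices, with the following property. A point $u$ is represented by a cusp if and only if $u\in\Lambda$ and $\Lambda/\langle T,u\rangle$ is cyclic of order prime to $p$. Here $\langle T,u\rangle$ is the affine lattice generated by $u$ and the vertices of $T$.
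\end{lem}

We call such points $u$ {\em admissible}.

\begin{proof}
Let $Z$ be the group of divisors of degree $0$ supported at the special points of $E$, and let $G\subset E$ be its image. The divisors of the $f^\varphi$ are principal, so $G$ is finite.

The vertices $m$ of $T$ correspond to the differences $D_m$ of cyclically consecutive special points. A rational point $u$ of the span of $T$ defines $\chi_u:Z\to\Q/\Z$, which sends $D_m$ to the barycentric coordinate of $u$ at $m$. Its value on the divisor of $f^\varphi$ is $\pm\varphi(u)$. Let $\Lambda$ be the set of $u$ for which $\chi_u$ factors through $G$. Then $\Lambda\subset\Z^2$, and the kernel of $\chi_u$ in $G$ is dual to $\Lambda/\langle T,u\rangle$.

At a cusp $E$ is a Tate curve, and retraction to its cycle gives a character of $G$. The edges of a cycle dual to $u$ have lengths proportional to the barycentric coordinates of $u$. Conversely, these lengths determine the slopes. So the cusp represents $u$ exactly when its character is $\pm\chi_u$. The kernel of this character consists of roots of unity, which proves necessity.

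Conversely, suppose that the kernel of $\chi_u$ is cyclic of order prime to $p$. Choose a character $\alpha:G\to k^*$ that is injective on it. Then $\gamma\mapsto\alpha(\gamma)q^{\chi_u(\gamma)}$ embeds $G$ in the Tate curve. Write $G=\Z/n_1\times\Z/n_2$ with $n_1\mid n_2$. Replacing $\alpha$ by a power, we can make the Weil pairing on $G[n_1]$ the same as in $E$.

By Igusa's theorem \cite{Ig}, \cite[Chapter 12]{KM}, the monodromy on the geometric $Np^j$-torsion points of a generic elliptic curve, where $p\nmid N$, is $SL_2(\Z/N)\times(\Z/p^j)^*$ up to sign. It is transitive on embeddings of $G$ with a given Weil pairing. So the pointed Tate curve lies on the image of $B_\rho$ in the moduli space, and its limit is the required cusp.
\end{proof}

\begin{lem}\label{bubble}
Let $\TT$ be a regular triangulation whose vertices are the boundary lattice points and $g-1$ interior points. Let $u$ be a lattice point inside an interior edge $[a,b]$.
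\begin{enumerate}
\item If the configuration obtained by adding $u$ occurs, then $u$ is admissible for an elliptic wall over $\TT$. The elliptic component is dual to $[a,b]$ or to one of the two adjacent triangles.
\item Conversely, suppose that $u$ is admissible for such a wall. Then a path leads from this wall to the triangulation obtained by inserting $u$. It preserves the triangles of $\TT$ not adjacent to $[a,b]$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a generic tropical curve $C_0$ dual to $\TT$. Consider the curves obtained from $C_0$ by replacing a subsegment of the edge dual to $[a,b]$ with two parallel edges dual to $[a,u]$ and $[u,b]$. Let $\delta,\delta'\ge0$ be the distances from this subsegment to the two endpoints of the edge. The points of our cone complex that map to such curves form a finite graph, with edges in chambers and vertices in walls.

Suppose that $\delta>0$ and that the subsegment is not a point. Then $f^\psi$ is constant on the flat component. If $\delta'=0$, this gives $\lambda'^{h'}=1$, so $\lambda'$ is constant. If $\delta'>0$, all vertices are $3$-valent. In both cases Lemma \ref{balance} applies, and the same holds with $\delta$ and $\delta'$ exchanged.

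Therefore a walk in the graph along which $\delta+\delta'$ is strictly monotone can be continued. It stops only at the wall (W3), where $\delta=\delta'=0$, or at an elliptic wall, where the subsegment is a point.

For (1), reach the wall (W3) by Lemma \ref{path} and leave it at a point where $\lambda=1$. For (2), start at the cusp representing $u$, walk to the wall (W3), and apply Lemma \ref{cross}(2).
\end{proof}

\section{Statement of the main theorems}

\begin{thm}\label{main}
Let $p$ be an odd prime. For all $\Delta$ and $g$, and any $\ppp$ in tropical general position,
$$N_p^{\irr}(g,\Delta)=\sum_{C\ \mathrm{irreducible}}\mult_p(C),\qquad N_p(g,\Delta)=\sum_C\mult_p(C).$$
The sums run over tropical curves of genus $g$ and degree $\Delta$ through $\ppp$.

More precisely, for a Zariski general $\qq$ with $\Log\qq=\ppp$, each $C$ is the tropicalization of exactly $\mult_p(C)$ distinct curves through $\qq$. For $p=2$ it is the tropicalization of at least one and at most $\mult_2(C)$ curves.
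\end{thm}

Since $N_C$ contains the vectors $v_i$, comparison with \cite[Theorem 1]{Mi} gives the following.

\begin{cor}
Suppose that $p$ is odd and does not divide the index of the lattice spanned by the $v_i$. Then $N_p^{\irr}(g,\Delta)$ equals the corresponding number over $\C$ for every $g$. If the toric surface of $\Delta$ is smooth, this holds for all odd $p$.
\end{cor}

The main ingredient of Theorem \ref{main} is the next statement.

\begin{thm}\label{imm}
Let $p$ be odd. The general curve of a Severi component is immersed if and only if it does not factor through an isogeny of tori of degree $p$.
\end{thm}

Both theorems need the assumption $p\ne2$. The polygon in the following example is a kite; kites appear in \cite{CHT22} as a source of other anomalies in small characteristic.

\begin{exa}
Let $\Delta$ have vertices $(-1,0)$, $(0,\pm1)$, $(2,0)$, and let $g=1$. The $v_i$ span $\Z^2$, so $\mult_2=\mult$ and no curve factors through an isogeny of degree $2$. The curves have equations
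$$ay+b/y+P(x)=0,\qquad P=c_{-1}/x+c_0+c_1x+c_2x^2.$$
Over $\C$ the singular ones are cut out by the product of the discriminants of the two cubics $x(P\pm2\sqrt{ab})$. This has degree $8$, so $\sum\mult_2(C)=8$.

In characteristic $2$ a singular point satisfies $ay=b/y$, and hence $P=P'=0$. Its quadratic part has no mixed term, so it is not a node. On a curve of genus $1$ it has $\delta$-invariant $1$, so it is a cusp. The discriminant of $xP$ is $(c_{-1}c_2+c_0c_1)^2$, and therefore $N_2^{\irr}(1,\Delta)\le2$.
\end{exa}

\section{Proof of the main theorems}

Up to the last subsection $p$ is odd, $V$ is a fixed Severi component, and $\varphi$ denotes an affine function $\Z^2\to\F_p$.

\subsection{Moving a point of a configuration}
Consider an elliptic wall dual to a triangle $T=(w,x,y)$. Choose coordinates in $\Lambda$ so that
\begin{equation}\label{coord}
x=(0,0),\qquad y=(l,0),\qquad w=(m,H),\qquad l,H>0.
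\end{equation}
The {\em first row} consists of the interior lattice points $(i,1)$ of $T$. Here $i$ ranges over an open interval of length $l(1-1/H)$ with left endpoint $m/H$. Such a point is admissible if and only if $p\nmid\gcd(l,m-Hi)$.

If $H\ge3$ and $T$ has an interior point in $\Lambda$, the first row is not empty. For $l\ge2$ this is clear from the length. For $l=1$ we may assume $0\le m<H$. Interior points then exist only for $m\ge2$, and $(1,1)$ is one of them.

\begin{lem}\label{move1}
Suppose that $\varphi(x)=\varphi(y)=\varphi(u)=0\ne\varphi(w)$ for an interior point $u\in\Lambda$ of $T$. Then there is an admissible point $u'$ with $\varphi(u')\ne0$. It lies inside $T$ or on $(x,y)$, and the latter happens only if $x\equiv y$.
\end{lem}

\begin{proof}
Write $\varphi(i,j)=\mu i+\nu j$.

Suppose that $\mu=0$. Then $\nu H\ne0$ and the height of $u$ is divisible by $p$, so $H\ge4$. Any admissible point of the first row will do. If $p\nmid l$, all its points are admissible. If $p\mid l$, the interval has length at least $9/4$, and one of any two consecutive points is admissible.

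Suppose that $\mu\ne0$. Then $p\mid l$, so $x\equiv y$. If $p\nmid H$, take $u'=(1,0)$. If $p\mid H$, then $p\nmid m$ and the whole first row is admissible. The interval has length at least $2$ and a non-integer left endpoint. So it contains two consecutive integers, and $\varphi$ is non-zero at one of these points.
\end{proof}

To {\em replace} $u\in A$ by $u'$ means to follow a path to a triangulation of $(A\smallsetminus\{u\})\cup\{u'\}$.

\begin{lem}\label{move2}
Suppose that $A$ occurs. Let $u$ lie on an interior edge $[a,b]$ of a regular triangulation with vertex set $A\smallsetminus\{u\}$, and let $u\equiv a\not\equiv b$. Then $u$ can be replaced either by a point of $(a,b)$ congruent to neither $a$ nor $b$, or by an interior point of an adjacent triangle.
\end{lem}

\begin{proof}
Take the elliptic wall of Lemma \ref{bubble}(1), with coordinates $a=(0,0)$, $b=(l,0)$, $u=(j,0)$. The congruences give $p\nmid l$ and $p\mid j$, so $l\ge4$.

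If $T$ is a triangle with $H\ge2$, its first row is non-empty and admissible. Otherwise $(1,0)$ and $(2,0)$ are admissible. Neither is congruent to $a$, and at most one is congruent to $b$. Now apply Lemma \ref{bubble}(2).
\end{proof}

\begin{lem}\label{move3}
Suppose that $A$ occurs. Let $(w,x,y)$ be a triangle of a regular triangulation $\TT$ of some polygon, with all vertices in $A$. Suppose that this triangle contains further points of $A$, none of them on $[x,y]$. Suppose that $\varphi(w)\ne0$ and that $\varphi$ vanishes at all other points of $A$ in the triangle.

Then one of the further points $u$ can be replaced by a point $u'$ of the triangle with $\varphi(u')\ne0$. The point $u'$ is on $[w,x]\cup[w,y]$ only if $u$ is.

If $x\not\equiv y$, the path can be chosen to preserve every triangle of the initial chamber that belongs to $\TT$ and does not contain $w$.
\end{lem}

\begin{proof}
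The further points are interior to $\Delta$. Otherwise a side from $w$ would lie in $\dd\Delta$, and $\varphi$ would vanish at two consecutive lattice points of this side, hence at $w$.

Suppose first that some ray from $w$ contains two other points of $A$ in the triangle. Let $u$ and $x'$ be the nearest two, in this order. Insert $x'$ if it is not a vertex, and then all remaining points except $u$. Now $u$ lies on the edge $[w,x']$. Lemmas \ref{path} and \ref{cross}(2) replace it by $w+x'-u$.

Otherwise order the points by their direction from $w$, from $x$ to $y$. Let $u$ be the first among those farthest from the line $xy$, and let $x',y'$ be its neighbors in this order. Then $u$ is interior to $(w,x',y')$ and is the only further point in it.

We have $y'\in\conv(w,x',y)$ or $x'\in\conv(w,x,y')$. Indeed, otherwise the broken line $x,x',y',y$ would bulge away from $w$ at both inner vertices and would leave the triangle. So inserting $x'$ and $y'$ in a suitable order creates the triangle $(w,x',y')$. Insert all remaining points except $u$ and go to the elliptic wall by Lemma \ref{path}. Take the cusp given by Lemma \ref{move1}, and apply Lemma \ref{bubble}(2) if $u'\in(x',y')$.

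The only triangles affected contain $w$, or are adjacent to $[x',y']$ when this edge is null. If $x\not\equiv y$, the latter lie inside $(w,x,y)$.
\end{proof}

\begin{prop}\label{nonull}
Some chamber is dual to a triangulation without null triangles.
\end{prop}

\begin{proof}
Consider pairs $(A,\TT)$ where $A$ occurs and $\TT$ is a regular triangulation of $\Delta$ without null triangles, whose vertices lie in $A$ and include all boundary lattice points. Such pairs exist. Indeed, insert the boundary points in the order given by a generic linear function. Then every triangle has a primitive side on $\dd\Delta$.

Call the points of $A$ that are not vertices of $\TT$ {\em free}. Choose a pair with the fewest free points and, subject to this, with the fewest free points on edges. Inserting any free point creates a null triangle. So a free point inside a triangle is congruent to two of its vertices. If a free point is on an edge $[a,b]$, then $a\not\equiv b$ and the point is congruent to $a$ or $b$. This remains true after any replacement of free points.

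Suppose that an edge contains free points. Consider triples $a',u,b'$ of consecutive points of $A$ on it. Inserting all free points except $u$ makes $[a',b']$ an edge. If $a'\not\equiv b'$ for some triple, Lemma \ref{move2} contradicts either the preceding paragraph or our second minimality. Otherwise the two classes alternate along the edge. Then Lemma \ref{cross}(2) replaces $u$ by $a'+b'-u\equiv2a'-u$. This lies in neither class since $p$ is odd, again a contradiction.

So any free point is inside a triangle $(w,x,y)$ with $x\equiv y\not\equiv w$, and all free points of this triangle are congruent to $x$. Choose $\varphi$ with $\varphi(x)=0\ne\varphi(w)$. Lemma \ref{move3} gives a free point $u'\not\equiv x$ inside the triangle or on $[x,y]$, which is impossible. Hence there are no free points.
\end{proof}

\subsection{Common zeros of the logarithmic forms}
Suppose that the general curve of $V$ is not immersed. We may choose $B$ so that a common zero of the forms $\omega_\varphi$ extends to a section $z$ of the stable family.

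The forms extend to sections of the relative dualizing sheaf twisted by $D$. On a component dual to a cell, the residues of $\omega_\varphi$ are the increments of $\varphi$ along the sides. A form with exactly two simple poles on a rational component has no zeros as a differential. So $z$ cannot be a smooth point of such a component.

\begin{lem}\label{node}
Suppose that $z$ is at a node over some stratum. Then the dual edge is null, and the values of the differentials $\omega_\varphi$ on the two branches are linearly dependent as functions of $\varphi$.
\end{lem}

\begin{proof}
All residues at the node vanish, so the edge is null. Let $tt'=q$ be the equation of the node. Factor $f^\varphi$ into a function on the base, a power of $t$, a unit series in $t$ and a unit series in $t'$. This gives
\begin{equation}\label{annulus}
\omega_\varphi=\bigl(tU_\varphi(t)-t'U'_\varphi(t')\bigr)\frac{dt}t.
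\end{equation}
Neither $t$ nor $t'$ vanishes identically on $z$. Hence $U_\varphi U'_\chi-U_\chi U'_\varphi$ vanishes on $z$ for all $\varphi,\chi$, and so it vanishes at the node.
\end{proof}

For a subdivision into non-null triangles, only two possibilities remain.
\begin{itemize}
\item[(Z1)] The point $z$ is smooth, on the component of a degenerate triangle without null sides.
\item[(Z2)] The point $z$ is the node dual to a null edge $[a,a']$. The adjacent triangles $(x,a,a')$ and $(y,a,a')$ are annihilated by the same non-constant $\varphi$.
\end{itemize}
In (Z1), $z$ is the unique zero of a non-zero form on a rigid component. In (Z2), the two components have no common zero of the forms except this node. So in both cases $z$ stays in place along any path preserving the triangles involved.

\begin{lem}\label{genus1}
In the situation of Lemma \ref{move1}, suppose that $x\not\equiv y$. Then $z$ is not a smooth point of the elliptic component.
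\end{lem}

\begin{proof}
Suppose that it is. The triangle $T$ is not degenerate, so $p\nmid lH$ and barycentric coordinates of lattice points are $p$-integral. We first prove the following claim.
\begin{itemize}
\item[$(*)$] Every admissible interior point has one barycentric coordinate divisible by $p$, and the other two are equal.
\end{itemize}
Consider the family of three-pointed genus $1$ curves over $B_\rho$ near the corresponding cusp. Case (Z2) is impossible as $T$ is not degenerate. So $z$ specializes to a component as in (Z1), and one coordinate is divisible by $p$. The other two are proportional to the thicknesses of the two nodes of this component.

Let $\chi\ne0$ vanish on its triangle. On both neighboring components $\omega_\chi$ has exactly two poles, so $U'_\chi(0)$ is a unit in \eqref{annulus}. Divide $\omega_\chi$ by a power of a uniformizer so that its restriction to our component is non-zero. Substituting $t'=q/t$ shows that this restriction has poles only at the nodes of least thickness, and that these poles are double. If the thicknesses differ, it has one double pole and hence no zeros. This contradicts its vanishing at $z$ and proves $(*)$.

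The height of $u$ is divisible by $p$, so $H>p$. The first row is non-empty and admissible. By $(*)$, a point of it has coordinates $(1/H,1/H,1-2/H)$, up to exchanging $x$ and $y$. Moreover $H\equiv2\pmod p$, so $H\ge5$.

If $l=1$, all interior points of $\Lambda$ are admissible, and $(2/H,2/H,1-4/H)$ violates $(*)$. If $l\ge2$, the first row also contains $(1/H,\,1/H+1/l,\,1-2/H-1/l)$. Then $(*)$ forces $3/H+1/l=1$, so $H=6$. This contradicts $H\equiv2\pmod p$.
\end{proof}

\subsection{Proof of Theorem \ref{imm}}
If $f$ factors through an isogeny of degree $p$, then $\omega_\varphi=0$ for some non-constant $\varphi$. The remaining forms are proportional and $\deg(K_Y+D)>0$, so $f$ is not an immersion.

Suppose now that the general curve neither factors nor is immersed. Apply Lemma \ref{frob} to a valuation of $k(B)$ in a chamber. It shows that no non-constant $\varphi$ vanishes on a configuration that occurs. Start from the chamber of Proposition \ref{nonull}. We use only paths preserving the triangles in (Z1) or (Z2), and we let $\varphi\ne0$ vanish on these triangles.

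\smallskip
{\em Case 1: $z$ is as in {\rm(Z1)}, on a triangle $\tau$.} Choose a reachable configuration $A$ and $w\in A$ with $\varphi(w)\ne0$, such that $\conv(\tau,w)$ has minimal area. Insert $w$ into the triangulation $\{\tau\}$. The sides of $\tau$ are not null, so by Lemma \ref{move3} and minimality the new triangles contain no further points of $A$. Also $w$ is not collinear with a side of $\tau$, since $\varphi$ vanishes at all lattice points of such a line.

If $\conv(\tau,w)$ is a quadrilateral, go to a wall having it as a cell, by Lemma \ref{path}. There $z$ is a smooth point of a rational component on which $\omega_\varphi$ has exactly two poles. This is impossible.

Otherwise a vertex $u$ of $\tau$ is interior to the triangle $\conv(\tau,w)$. Go to an elliptic wall having this triangle as a cell. There $z$ is a smooth point of the elliptic component, contrary to Lemma \ref{genus1}.

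\smallskip
In the remaining cases $z$ is as in (Z2). Let $L$ be the line through $a$ and $a'$.

\smallskip
{\em Case 2: some reachable configuration has a point $w\notin L$ with $\varphi(w)\ne0$.} We may assume that $w$ is on the same side of $L$ as $x$, and that $S=\conv(x,a,a',w)$ has minimal area. Insert $w$ and then $y$ into $\{(x,a,a')\}$. The edges $[x,a]$ and $[x,a']$ are not null. As in Case 1, $S$ contains no further points of $A$, and it is a quadrilateral or a triangle with $x$ inside. Go to a wall having $S$ and $(y,a,a')$ as cells.

We claim that $z$ is still at the node dual to $[a,a']$, and that $\omega_\varphi$ has a non-zero value there on the component of $S$. For a quadrilateral both claims hold because $\omega_\varphi$ has exactly two poles.

For a triangle, let $\chi\ne0$ vanish at $a$, $a'$ and $w$. Then $\chi(x)\ne0$, so $\omega_\chi$ has non-zero residues at the cusp representing $x$. Hence $\omega_\chi$ is a non-zero holomorphic form on the elliptic component. It has no zeros, which gives the first claim. Next take the cusp given by Lemma \ref{move1}. There $\omega_\varphi$ has exactly two poles on the rational component containing our node. Its value at the node is therefore non-zero at this cusp, and hence generically on $B_\rho$.

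On the component of $(y,a,a')$ the form $\omega_\varphi$ is zero, while some other form has a non-zero value at the node. This contradicts Lemma \ref{node}.

\smallskip
{\em Case 3: in every reachable configuration, all points with $\varphi\ne0$ lie on $L$.} Among them choose $w$ nearest to $[a,a']$, say beyond $a'$. By Lemma \ref{move3}, the triangles $(w,x,a')$ and $(w,y,a')$ contain no further points of $A$. Go to a wall (W3) with cells $(a,w,x)$ and $(a,w,y)$.

Use the coordinates of \eqref{ratio}, with the node dual to $[a,a']$ at $t=t'=1$. Modulo $p$, the vector $x-a$ is non-zero and is killed by the linear part of $\varphi$, whereas the direction of $L$ is not. Hence $p\nmid h$. On the two components we have
$$\omega_\psi=-h\frac{dt}t,\quad\omega_\varphi=\frac{\varphi(w)\,dt}{t-\lambda};\qquad
\omega_\psi=-h'\frac{dt'}{t'},\quad\omega_\varphi=-\frac{\varphi(w)\,dt'}{t'-\lambda'}.$$
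Since $\omega_\varphi$ has no zeros on them, $z$ is still at the node. Lemma \ref{node} gives
$$h(1-\lambda)+h'(1-\lambda')=0$$
on $B_\rho$. The functions $\lambda$ and $\lambda'$ are non-constant and have a common zero. So $p\mid h+h'$, and therefore $\lambda=\lambda'$. Now \eqref{ratio} gives $h=h'$, and so $p\mid2h$. This contradiction finishes the proof.\qed

\subsection{Proof of Theorem \ref{main}}
Let $C$ be irreducible. The isogeny $N_C\otimes K^*\to(K^*)^2$ is bijective on points. By Lemma \ref{frob}, the lifts of $C$ correspond bijectively to its lifts in the torus $N_C\otimes K^*$. In the lattice $N_C$ the ends of $C$ remain primitive and its multiplicity is $\mult_p(C)$. So we may assume that $\iota(C)=1$.

For general $\qq$ the points $Q_j$ are smooth points of the image curves, by a dimension count. Hence distinct lifts have distinct images. Proposition \ref{length} now gives between $1$ and $\mult(C)$ curves, for any $p$.

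Let $p$ be odd. For general $\qq$, every lift is a general curve of a Severi component with $n$ general points $\pi_j$ on it. It does not factor through an isogeny of degree $p$, because its slopes span $\F_p^2$. By Theorem \ref{imm} it is immersed. Since $h^0(K_Y+D)=n$ and the $\pi_j$ are general, $H^0(K_Y+D-\sum\pi_j)=0$. So the scheme of Proposition \ref{length} is reduced, and there are exactly $\mult(C)$ lifts.

Finally consider reducible curves, algebraic or tropical. A component of genus $g_i$ with $s_i$ ends passes through at most $s_i+g_i-1$ of the general points. These numbers add up to at most $n$, so the components partition the points and each passes through the maximal number. Thus the components lift independently, and their lifts are distinct. A straight line has exactly one lift, a coset of a subtorus. This proves the formula for $N_p(g,\Delta)$.\qed

\begin{thebibliography}{99}

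\bibitem{CHT22} K. Christ, X. He, I. Tyomkin, {\em Degeneration of curves on some polarized toric surfaces}, J. Reine Angew. Math. {\bf 787} (2022); arXiv:2012.06766.

\bibitem{CHT23} K. Christ, X. He, I. Tyomkin, {\em On the Severi problem in arbitrary characteristic}, Publ. Math. IH\'ES {\bf 137} (2023); arXiv:2005.04134.

\bibitem{CHT25} K. Christ, X. He, I. Tyomkin, {\em The irreducibility of Hurwitz spaces and Severi varieties on toric surfaces}, arXiv:2501.16238.

\bibitem{GM} A. Gathmann, H. Markwig, {\em The numbers of tropical plane curves through points in general position}, J. Reine Angew. Math. {\bf 602} (2007); arXiv:math/0504390.

\bibitem{GP} L. Gerritzen, M. van der Put, {\em Schottky groups and Mumford curves}, Lecture Notes in Math. 817, Springer, 1980.

\bibitem{Ig} J. Igusa, {\em On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan {\bf 20} (1968).

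\bibitem{dJ} A. J. de Jong, {\em Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES {\bf 83} (1996).

\bibitem{KM} N. Katz, B. Mazur, {\em Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, Princeton, 1985.

\bibitem{LT} L. Lang, I. Tyomkin, {\em A note on the Severi problem for toric surfaces}, arXiv:2007.11550.

\bibitem{MD} Yu. Manin, V. Drinfeld, {\em Periods of $p$-adic Schottky groups}, J. Reine Angew. Math. {\bf 262/263} (1973).

\bibitem{Mi} G. Mikhalkin, {\em Enumerative tropical algebraic geometry in $\R^2$}, J. Amer. Math. Soc. {\bf 18} (2005); arXiv:math/0312530.

\bibitem{Ty12} I. Tyomkin, {\em Tropical geometry and correspondence theorems via toric stacks}, Math. Ann. {\bf 353} (2012); arXiv:1001.1554.

\bibitem{Ty13} I. Tyomkin, {\em On Zariski's theorem in positive characteristic}, J. Eur. Math. Soc. {\bf 15} (2013); arXiv:1103.3180.

\end{thebibliography}

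\end{document}
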